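\documentclass[12pt]{amsproc}
\usepackage{amssymb}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{problem}[theorem]{\sc Problem}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\pr}{pr}

\title[On $C^*$-superrigidity of wreath products]{On $C^*$-superrigidity of amenable wreath products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract} We prove that the wreath product $\Z\wr\Z$ is determined among all discrete groups by its $C^*$-algebra. This settles the question, recorded in \cite{acf}, whether an amenable ICC group can be $C^*$-superrigid. We also show that every finitely generated residually finite amenable group is a retract of a finitely generated amenable ICC $C^*$-superrigid group.
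\end{abstract}
\maketitle

\section{Introduction} A discrete group $G$ is called $C^*$-superrigid if every discrete group $H$ with $C_r^*(H)\cong C_r^*(G)$ is isomorphic to $G$. Nothing is assumed about $H$, and the isomorphism is not required to respect the canonical traces. The property can already fail for finite groups, as the two groups of order four show.

Torsion-free abelian groups are $C^*$-superrigid \cite{sch}. The same was proved by Eckhardt and Raum for finitely generated torsion-free nilpotent groups of class two \cite{er}, and by Omland for free nilpotent groups \cite{om}. Results on torsion-free virtually abelian groups have been announced in \cite{ckrtw}. All these groups are virtually nilpotent.

Examples of a different kind are found among ICC groups, that is, nontrivial groups in which every nontrivial conjugacy class is infinite. Ioana, Popa and Vaes constructed ICC groups that are determined by their von Neumann algebras \cite{ipv}, and rigidity of von Neumann algebras led to non-amenable $C^*$-superrigid groups \cite{ci,acf}. This route is closed to amenable groups, because by Connes' theorem all countable amenable ICC groups have the same von Neumann algebra \cite{con}. Ariza Mej\'ia, Chifan and Fern\'andez Quero \cite{acf} point out that the following question is open.

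\medskip
Does there exist an amenable ICC group which is $C^*$-superrigid?
\medskip

We answer it in the affirmative. We show that the restricted wreath product $\Z^d\wr\Gamma$ is $C^*$-superrigid for every infinite polycyclic-by-finite group $\Gamma$ and every $d\geq1$. The same holds if $\Gamma$ is any infinite residually finite amenable group which has $d$ generators and satisfies $H^2(\Gamma,\Z\Gamma)=0$ (Theorem \ref{main}). Thus there are uncountably many finitely generated examples, and some of them are not elementary amenable (Theorem \ref{retract}).

Regular wreath products are also the means by which Belyaev, Grigorchuk and Shumyatsky \cite{bgs} obtained residually finite groups with just-infinite $C^*$-algebras. They work in a tower of wreath products whose active groups permute the coordinates regularly. An element placed in a single coordinate then has independent translates, and this lets them cut an arbitrary ideal down to a base subgroup. So the ideals can be read off from the group. We too use regularity of the action, but to read off the group from the algebra. Our tower consists of the regular wreath products $\Z^d\wr Q$, where $Q$ runs over finite quotients of $\Gamma$. A character placed in a single coordinate induces an irreducible representation in which the ideal generated by the base subgroup acts by compact operators. As the character moves around the circle, the eigenvalues of these operators reveal the base subgroup of the unknown group $H$.

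In Section 2 we recover the finite quotients from the topology of the spectrum. Topology of the spectrum is also the basic tool in the work on abelian and nilpotent groups cited above. In Section 3 we show that $H$ is an extension of an abelian group by $\Gamma$. The proof is completed in Section 4 with the help of Kato's parallel transport \cite{kato,simon}. Our method depends on finite quotients, and it leaves the following open.

\begin{problem} Is $\Z\wr\Gamma$ $C^*$-superrigid for every infinite amenable group $\Gamma$?
\end{problem}

\section{Finite-dimensional representations}
All representations are unitary, characters are one-dimensional, and $\T$ is the unit circle. For a group $L$ we write $\bar L$ for the abelianization of $L$ modulo torsion, and $\rk L$ for the rank of $\bar L$. The group $T(L)=\Hom(\bar L,\T)$ is the identity component of the group of characters of $L$. It has covering dimension $\rk L$, and $\bar L$ is identified with the group $H^1(T(L))$ of homotopy classes of maps $T(L)\to\T$. We put
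$$\beta_H(m)=\sup\{\rk L;\ L\leq H,\ [H:L]\leq m\}.$$

A group acts on the characters of a normal subgroup by $(h\psi)(a)=\psi(h^{-1}ah)$. Let $L$ have finite index in $H$, and let $L_0$ be its normal core. Call a character $\psi$ of $L$ regular if the stabilizer of $\psi|_{L_0}$ in $H$ is $L$. By Clifford theory $\Ind_L^H\psi$ is then irreducible. The regular characters form an open set, on which the passage from $\psi$ to the class of $\Ind_L^H\psi$ is locally injective. If $L$ is normal, this class determines the orbit of $\psi$, and it is irreducible only for regular $\psi$. Recall also that if $L_0\leq K\leq H$, then $\Hom(K,\R)$ is the space of $K$-fixed vectors in $\Hom(L_0,\R)$.

We begin with two lemmas on arbitrary amenable groups.

\begin{lemma}\label{local} Let $H$ be amenable, and let $\rho_z$ be a continuous family of irreducible representations of $H$ on $\C^n$, parametrized by a manifold $Z$. There are a nonempty open set $Z_0\subseteq Z$, a subgroup $L$ of finite index, a representation $\sigma$ of $L$ and a continuous map $z\mapsto\chi_z$ from $Z_0$ to $T(L)$ such that
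$$\rho_z\cong\Ind_L^H(\sigma\otimes\chi_z)\qquad(z\in Z_0).$$
If $\dim\sigma=1$, the characters $\sigma\chi_z$ are regular. If the $\rho_z$ are pairwise inequivalent, then $\rk L\geq\dim Z$.
\end{lemma}
\begin{proof} By the Tits alternative \cite{tits} the group $\rho_z(H)$ is virtually soluble. Its closure is compact, so it is virtually abelian. By Baire's theorem there is an integer $e\geq1$ such that $E=\langle h^e;\ h\in H\rangle$ has abelian image for all $z$ in a nonempty open set.

In this set choose $z_0$ for which $\rho_{z_0}|_E$ involves the largest number of distinct characters. Take a self-adjoint element of $\C[E]$ separating them. Its spectral projections show that the isotypic components of $\rho_z|_E$ depend continuously on $z$ in a small connected neighbourhood $Z_0$ of $z_0$. The group $H$ permutes the components transitively, and by connectedness the permutation action does not depend on $z$. Let $L$ be the stabilizer of one component. Then $\rho_z\cong\Ind_L^H\sigma_z$, where $\sigma_z$ is a continuous family of representations on a fixed space $V$ and $\sigma_z(E)$ is scalar.

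The image of $L$ in $PU(V)$ has exponent dividing $e$, so it is finite by Burnside's theorem. Since the identity is isolated among the elements of order dividing $e$, the kernel of $L\to PU(V)$ does not depend on $z$. Nearby homomorphisms of a finite group into a compact Lie group are conjugate, and locally the conjugating element can be chosen continuously. After shrinking $Z_0$ we therefore have $\sigma_z\cong\sigma_{z_0}\otimes\chi_z$, with $\chi_z$ continuous and $\chi_{z_0}=1$. By connectedness $\chi_z\in T(L)$.

The claim on regularity holds because $E\leq L_0$. If the $\rho_z$ are inequivalent, then $z\mapsto\chi_z$ embeds a ball of dimension $\dim Z$ in $T(L)$.
\end{proof}

\begin{lemma}\label{beta} If $G$ and $H$ are amenable and $C^*(G)\cong C^*(H)$, then $\beta_G=\beta_H$.
\end{lemma}
\begin{proof} Let $k\leq\beta_H(m)$ be a positive integer. Choose $L\leq H$ of least index subject to $\rk L\geq k$, and a $k$-dimensional subspace $V$ of $\Hom(L,\R)$. For $h\notin L$ we have $\rk\langle L,h\rangle<k$, so $h$ fixes only a proper subspace of $V$. Hence the character $\exp(\sqrt{-1}\,v)$ is regular for some $v\in V$. By inducing from a small ball around $v$ we obtain a $k$-parameter family of pairwise inequivalent irreducible representations of dimension at most $m$. These are also representations of $G$, and Lemma \ref{local} gives $\beta_G(m)\geq k$. The lemma follows by symmetry.
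\end{proof}

From now on $\Gamma$ is an infinite, finitely generated, residually finite, amenable group and $d\geq1$. We assume that there are constants $0\leq c<d$ and $C$ such that
\begin{equation}\label{rank}
\rk\Lambda\leq c\,[\Gamma:\Lambda]+C\quad\text{for all $\Lambda\leq\Gamma$ of finite index.}
\end{equation}
This is automatic if $\Gamma$ is polycyclic-by-finite. By Schreier's formula it also holds if $\Gamma$ has $d$ generators. Set $G=\Z^d\wr\Gamma=M\rtimes\Gamma$, where $M$ is the free $\Z\Gamma$-module with basis $a_1,\dots,a_d$. The group $G$ is finitely generated, amenable, residually finite and ICC.

Let $H$ be a group whose reduced or full $C^*$-algebra is isomorphic to $A=C^*(G)=C^*_r(G)$. Then $H$ is countable, and $C_r^*(H)$ is nuclear, so $H$ is amenable \cite{lance}. We identify $C^*(H)$ with $A$, and write $u_g$ and $v_h$ for the unitaries representing $g\in G$ and $h\in H$. After multiplying the $v_h$ by a character of $H$, we may assume that $G$ and $H$ have the same trivial representation.

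If $K\leq G$ has finite index and $\Lambda$ is its image in $\Gamma$, then $\rk K\leq d[\Gamma:\Lambda]+\rk\Lambda$. Hence the function $\beta=\beta_G=\beta_H$ satisfies $\beta(m)\leq(d+c)m+C$. It follows that for all sufficiently large $n$ we have
\begin{equation}\label{large}
n\geq8\qquad\text{and}\qquad\beta(n/2)\leq dn-3.
\end{equation}

\begin{lemma}\label{level} Let $\Lambda$ be a normal subgroup of $\Gamma$ whose index $n$ satisfies \eqref{large}. Put $Q=\Gamma/\Lambda$ and $N=M\rtimes\Lambda$. There are a normal subgroup $L$ of $H$, an isomorphism $H/L\cong Q$ and a $Q$-equivariant homeomorphism $f\colon T(N)\to T(L)$ such that $f(1)=1$ and
$$\Ind_N^G\chi\cong\Ind_L^Hf(\chi)\qquad(\chi\in T(N))$$
as representations of $A$.
\end{lemma}
\begin{proof} Let $\mathcal R$ be the compact space of equivalence classes of $n$-dimensional representations of $A$, and define $p\colon T(N)\to\mathcal R$ by induction. We have $T(N)=X\times T(\Lambda)$, where $X$ is the dual of $\Z[Q]^d$. This is a torus of dimension $D\geq dn$.

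Let $\Omega$ be the set of those $\chi$ whose component in $X$ has trivial stabilizer in $Q$. Its complement is a finite union of subtori of codimension at least $dn/2$, so $p(\Omega)=\Omega/Q$ is a connected $D$-manifold. This manifold is open in $\mathcal R$. Indeed, in a representation close to $p(\chi)$, where $\chi\in\Omega$, the group $M$ has $n$ distinct eigenlines, and the generators of $\Gamma$ permute them as they do in $p(\chi)$. So this representation is induced from a character of $N$ close to $\chi$, and $T(N)$ is open in the group of characters.

Apply Lemma \ref{local} to $H$ and a small ball in $\Omega$. We obtain $Z_0$, $L$ and $\sigma$ with $\rk L\geq D>\beta(n/2)$. Therefore $[H:L]=n$ and $\sigma$ is a character. Define $p'\colon T(L)\to\mathcal R$ by $p'(\psi)=\Ind_L^H(\sigma\psi)$. The map $p'$ is injective near $\chi_z$ for $z\in Z_0$, and $p(Z_0)$ is open. Hence a neighbourhood of $\chi_z$ in $T(L)$ is homeomorphic to an open subset of $Z_0$. So the compact connected abelian group $T(L)$ is a torus of dimension $D$.

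Let $\Sigma$ be the set of those $\psi$ for which $\sigma\psi$ is not regular. It is a finite union of cosets of closed subgroups, whose dimensions are of the form $\rk\langle L,h\rangle$ with $h\notin L$. These dimensions are at most $\beta(n/2)\leq D-3$. Traces embed $\mathcal R$ in $\C^H$, and every coordinate of $p'$ is smooth. Thus $p'(\Sigma)$ is an inverse limit of compact sets of dimension at most $D-3$, and $\dim p'(\Sigma)\leq D-3$. Such a set is nowhere dense in a connected $D$-manifold and does not separate it \cite[Chapter IV]{hw}. So $\mathcal U=p(\Omega)\setminus p'(\Sigma)$ is connected and dense in $p(\Omega)$. The image of $p'$ meets $\mathcal U$ in a nonempty relatively closed set, which is open by invariance of domain. We conclude that the image of $p'$ contains $\mathcal U$, and hence the whole image of $p$.

In particular $p(1)=p'(\psi)$ for some $\psi$. Since $p(1)$ contains the trivial representation, Frobenius reciprocity gives $\sigma\psi=1$. So we may take $\sigma=1$. Next, $p(1)$ is the regular representation of $Q$. Thus every irreducible constituent of $\Ind_L^H1$ has multiplicity equal to its dimension. By Frobenius reciprocity again, $L$ acts trivially on $\Ind_L^H1$. This means that $L$ is normal.

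Let $T(N)^\circ$ and $T(L)^\circ$ be the sets of regular characters. Their complements are finite unions of submanifolds of codimension at least $3$, so both sets are connected with fundamental group $\Z^D$. The maps $p$ and $p'$ restrict to Galois coverings of degree $n$ over two connected $D$-manifolds. These manifolds are closed in the space of irreducible representations, and the first is contained in the second. By invariance of domain they coincide.

The fundamental group of this manifold thus has two normal subgroups $P_1,P_2\cong\Z^D$ of index $n$, corresponding to $p$ and $p'$. Every element of $P_2$ centralizes a subgroup of finite index in $P_1$, and hence centralizes $P_1$. As $Q$ acts faithfully on $P_1=H_1(T(N))$, we get $P_2=P_1$. So the two coverings are isomorphic. This yields an isomorphism $H/L\cong Q$ and an equivariant homeomorphism $f\colon T(N)^\circ\to T(L)^\circ$ with $p'f=p$.

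Every $\chi\in T(N)$ has arbitrarily small neighbourhoods whose regular part is connected. Hence the set of limit values of $f$ at $\chi$ is connected. It lies in a finite fibre of $p'$, so it is a point. Thus $f$, and likewise $f^{-1}$, extends continuously to the whole torus. Finally $f(1)=1$, because the fibre of $p'$ containing $1$ is a point.
\end{proof}

\section{Construction of the base subgroup of $H$}
Choose normal subgroups $\Lambda_1>\Lambda_2>\dots$ of $\Gamma$, with finite indices satisfying \eqref{large}, such that every subgroup of finite index contains one of them. Let $Q_k$, $N_k$, $L_k$, $f_k$ be as in Lemma \ref{level}, and let $\pi_k\colon H\to Q_k$ be the epimorphism with kernel $L_k$. Put $M_k=\Z[Q_k]^d$, and write $\pr_k$ for the natural maps onto $Q_k$ and $M_k$. Let $X_k$ be the dual of $M_k$. We regard its elements as characters of $N_k$ that are trivial on $\Lambda_k$.

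For $x\in X_k$ the representation $\rho_{k,x}=\Ind_{N_k}^Gx$ acts on $\ell^2(Q_k)$ by
$$u_m\delta_q=(qx)(m)\delta_q,\qquad u_\gamma\delta_q=\delta_{\gamma q}\qquad(m\in M,\ \gamma\in\Gamma).$$
By Lemma \ref{level} the same space has a second orthonormal basis $(e_q)_{q\in Q_k}$, depending on $x$, such that
$$v_le_q=f_k(qx)(l)e_q,\qquad v_he_q\in\T e_{\pi_k(h)q}\qquad(l\in L_k,\ h\in H).$$

For both $G$ and $H$, the representation $\rho_{k,1}$ is the regular representation of $Q_k$. It is contained in $\rho_{k+1,1}$, whence $L_{k+1}\leq L_k$. Set $B=\bigcap_kL_k$. For $b\in B$ let $j_k(b)\in H^1(X_k)=M_k$ be the homotopy class of the function $x\mapsto f_k(x)(b)$.

\begin{lemma}\label{tower} The following statements hold.
\begin{itemize}
\item[(a)] The group $B$ is abelian. The elements $u_m-1$ with $m\in M$ and the elements $v_b-1$ with $b\in B$ generate the same closed ideal $I$ of $A$.
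\item[(b)] The map $j_k\colon B\to M_k$ is an epimorphism, and $j_k(hbh^{-1})=\pi_k(h)j_k(b)$. If $j_k(b)=0$ for infinitely many $k$, then $b=1$.
\item[(c)] For $l>k$ there is $q\in Q_k$ such that $j_k=q\cdot\pr_kj_l$.
\end{itemize}
\end{lemma}
\begin{proof} The normalized traces of the $\rho_{k,x}$, averaged over $x\in X_k$, converge to the canonical trace of $G$, which is faithful on $A$. So the $\rho_{k,x}$ form a faithful family, even when $k$ is restricted to an infinite set. Since $B$ acts diagonally in each of them, it is abelian. The normalized traces of the $\rho_{k,1}$ converge to the canonical trace of $G/M$, and also to that of $H/B$. Both groups are amenable, so each of the two ideals in (a) equals $\bigcap_k\ker\rho_{k,1}$.

By (a), a character $\chi\in T(N_k)$ is trivial on $M$ if and only if $f_k(\chi)$ is trivial on $B$. Thus $f_k$ maps the subtorus $M^\perp=T(\Lambda_k)$ onto $B^\perp$, which is therefore also a subtorus. The kernels of the restriction maps from $H^1$ to these subtori are $M_k$ and the image of $B$ in $\bar L_k$. So $f_k^*$ maps the latter isomorphically onto the former. Hence $j_k$ is onto, and $j_k(b)=0$ implies that $v_b$ acts trivially in every $\rho_{k,x}$. Equivariance of $j_k$ follows from that of $f_k$. This proves (b).

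Let $x\in X_k\subseteq X_l$. Since $\rho_{k,x}$ is contained in $\rho_{l,x}$, we have $f_k(x)|_{L_l}=f_l(qx)$ for some $q\in Q_k$. On the connected dense set of those $x$ that have trivial stabilizer in $Q_k$, the element $q$ is unique and hence constant. So one $q$ serves for all $x\in X_k$, and (c) follows.
\end{proof}

Fix a nonprincipal ultrafilter $\omega$ on the indices $k$, and let $\mathbf Q=\prod_\omega Q_k$. We regard $\Gamma$ as a subgroup of $\mathbf Q$. The maps $\pi_k$ define a homomorphism $\pi_\omega\colon H\to\mathbf Q$ with kernel $B$. Denote its image by $\Gamma^*$. We want to show that $\Gamma^*$ is conjugate to $\Gamma$.

For $s\in Q_k$, $1\leq i\leq d$ and $z\in\T$, let $x(s,i,z)\in X_k$ take the value $z$ on $sa_i$ and the value $1$ on the other basis elements of $M_k$. For $s=(s_k)\in\mathbf Q$ the same symbol denotes the sequence of characters $x(s_k,i,z)$, considered modulo $\omega$. By a configuration we mean a sequence
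$$x=(x_k)=x(s,i,z)\,x(s',i',w).$$
The group $\mathbf Q$ acts on configurations, and $q\,x(s,i,z)=x(qs,i,z)$. To a configuration we attach the character
$$\varphi(x)=\lim_\omega f_k(x_k)|_B$$
of $B$, and the set $S(x)=\{q\in\mathbf Q;\ \varphi(qx)\neq1\}$. This set is a union of cosets $\Gamma^*q$, and $S(qx)=S(x)q^{-1}$.

\begin{lemma}\label{equi} Fix $s,s',i,i'$ and $b\in B$, and let $\varepsilon>0$. There is a number $r$ such that for all $k,z,w$ at most $r$ of the values $f_k(qx_k)(b)$, $q\in Q_k$, differ from $1$ by more than $\varepsilon$. As functions of $(z,w)$, these values form an equicontinuous family indexed by $k$ and $q$.
\end{lemma}
\begin{proof} The values in question are the eigenvalues of $\rho_{k,x_k}(v_b)$. Since $Q_k$ permutes the coordinates regularly, the rank of $\rho_{k,x_k}(u_m-1)$ is bounded in terms of $m\in M$ alone. By Lemma \ref{tower}(a), the element $v_b-1$ is within $\varepsilon$ of the algebraic ideal generated by the $u_m-1$. This gives the first claim.

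For any $a\in A$ the maps $(z,w)\mapsto\rho_{k,x_k}(a)$ are equicontinuous in norm, because this is so for $a\in\C[G]$. At a given point, the spectrum of $\rho_{k,x_k}(v_b)$ is covered by the disc of radius $\varepsilon$ about $1$ and $r$ further points. On a ball about the given point, of radius independent of $k$, the spectrum stays in the $\varepsilon/(r+1)$-neighbourhood of this set. The components of that neighbourhood have diameter at most $4\varepsilon$. Each of our functions is continuous, so it maps the ball into one component.
\end{proof}

Consequently $\varphi(qx)$ depends continuously on $(z,w)$, and $q\in S(x)$ is an open condition on $(z,w)$. In particular:
\begin{itemize}
\item[$(*)$] if $S(x)$ consists of the same finite number of cosets for all $(z,w)$ in a connected set, then $S(x)$ is constant on that set.
\end{itemize}

Let $\rho_x$ be the ultraproduct of the representations $\rho_{k,x_k}$. Its space contains two orthonormal families $\delta_q$ and $e_q$, indexed by $q\in\mathbf Q$. Let $V_x$ be the closed span of the ranges of the operators in $\rho_x(I)$. It is spanned by the ranges of the $v_b-1$. By Lemma \ref{equi}, each of these operators is a norm limit of operators of finite rank supported on vectors $e_q$ with $q\in S(x)$. Therefore
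\begin{equation}\label{essential}
V_x=\bigoplus_{\Gamma^*q\,\subseteq\,S(x)}\Ind_B^H\varphi(qx).
\end{equation}
The space $V_x$ is also spanned by the ranges of the $u_m-1$, and so it can be computed from the vectors $\delta_q$. We will compare the two descriptions.

\begin{lemma}\label{coset} There is $g\in\mathbf Q$ such that $\Gamma^*=g\Gamma g^{-1}$ and $S(x(1,i,z))=g\Gamma$ for all $i$ and all $z\neq1$.
\end{lemma}
\begin{proof} Let $x=x(1,i,z)$ with $z\neq1$. Then $V_x$ is spanned by the $\delta_\gamma$ with $\gamma\in\Gamma$. It is induced from a character of $M$ with trivial stabilizer in $\Gamma$, and so it is irreducible. By \eqref{essential} and $(*)$, the set $S(x)$ is a single coset $\Gamma^*g_i$ which does not depend on $z$. Put $g=g_1$.

For $(s,i)\neq(1,1)$ and $0\leq t\leq1$ consider the configuration
$$x^t=x(1,1,z_t)\,x(s,i,w_t),\qquad z_t=e^{\sqrt{-1}\,\pi(1-t)/2},\quad w_t=e^{-\sqrt{-1}\,\pi t/2}.$$
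We have $S(x^0)=\Gamma^*g$ and $S(x^1)=\Gamma^*g_is^{-1}$.

Suppose first that $s\in\Gamma$. Then $V_{x^t}$ is again induced from a character of $M$ with trivial stabilizer. So $S(x^t)$ is a single coset for all $t$, and $(*)$ gives $\Gamma^*g=\Gamma^*g_is^{-1}$. It follows that $\Gamma^*g_i=\Gamma^*g$ for all $i$, and that $g\Gamma g^{-1}\leq\Gamma^*$.

Now assume that there exists $s\in g^{-1}\Gamma^*g\setminus\Gamma$, and take $i=1$. Then $S(x^0)=S(x^1)=\Gamma^*g$. Let $a_+,a_-\in A$ be the positive and negative parts of the imaginary part of $u_{a_1}$. For $0<t<1$ the space $V_{x^t}$ is spanned by the $\delta_q$ with $q$ in the two distinct cosets $\Gamma$ and $\Gamma s^{-1}$. It is the sum of the irreducible representations
$$V_+\cong V_{x(1,1,z_t)}\qquad\text{and}\qquad V_-\cong V_{x(1,1,w_t)}.$$
The element $a_+$ is nonzero only on $V_+$, and $a_-$ only on $V_-$.

By the first paragraph, $V_+\cong\Ind_B^H\psi$ for a character $\psi$ of $B$. If $S(x^t)$ were a single coset, then $V_{x^t}$ would be induced from a character of $B$ conjugate to $\psi$, and so would be irreducible. Hence $S(x^t)$ consists of exactly two cosets. By $(*)$ they are constant for $0<t<1$, and by openness at $t=0$ one of them is $\Gamma^*g$.

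Put $\sigma_t=\Ind_B^H\varphi(gx^t)$. We have shown that for every $t\in[0,1]$ exactly one of $\sigma_t(a_+)$ and $\sigma_t(a_-)$ is nonzero. Both conditions are open, since $\sigma_t$ is a strongly continuous family on $\ell^2(H/B)$. The first holds at $t=0$ and the second at $t=1$. This is a contradiction, so $\Gamma^*=g\Gamma g^{-1}$.
\end{proof}

\begin{theorem}\label{base} There are an epimorphism $\pi\colon H\to\Gamma$ with abelian kernel $B$ and an injective homomorphism of $\Z\Gamma$-modules $\mu\colon B\to M$ such that $\pr_k\mu(B)=M_k$ for all $k$. Moreover, the maps $f_k$ and $\pi_k$ can be chosen so that $j_k=\pr_k\mu$ and $\pi_k=\pr_k\pi$.
\end{theorem}
\begin{proof} Put $\pi(h)=g^{-1}\pi_\omega(h)g$, where $g=(g_k)$ is as in Lemma \ref{coset}. Let $b\in B$ and $s=(s_k)\in\mathbf Q$. The coefficient of $s_ka_i$ in $j_k(b)$ is the winding number of
$$z\mapsto f_k(x(s_k,i,z))(b).$$
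By Lemma \ref{equi} these functions converge uniformly along $\omega$ to the function $z\mapsto\varphi(s\,x(1,i,z))(b)$. So the coefficient is constant for $\omega$-almost all $k$, and by Lemma \ref{coset} it is zero unless $s\in g\Gamma$.

Thus the ultraproduct of the supports of the $j_k(b)$ is countable. An ultraproduct of a sequence of finite sets is finite or uncountable, so this one is finite. Hence there is a unique $\mu(b)\in M$ such that
$$j_k(b)=g_k\cdot\pr_k\mu(b)\quad\text{for $\omega$-almost all }k.$$
By Lemma \ref{tower}(b), the map $\mu$ is an injective homomorphism and $\mu(hbh^{-1})=\pi(h)\mu(b)$.

Fix $k$ and let $l$ tend to $\omega$ in Lemma \ref{tower}(c). Since $Q_k$ is finite, we get $j_k=c_k\cdot\pr_k\mu$ for some $c_k\in Q_k$. Replace $f_k(\chi)$ by $f_k(c_k\chi)$, and $\pi_k$ by $c_k^{-1}\pi_kc_k$. Then $j_k=\pr_k\mu$, and this map is onto. The elements $\pi_k(h)$ and $\pr_k\pi(h)$ now act in the same way on $M_k$, so they are equal.
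\end{proof}

\section{Superrigidity}
We keep the notation of Theorem \ref{base}. It remains to embed $H$ in $G$ and to show that $\mu$ is onto.

\begin{lemma}\label{split} Suppose that $H^2(\Gamma,\Z\Gamma)=0$ or that $\Gamma$ is polycyclic-by-finite. Then $\mu$ extends to an embedding $\iota\colon H\to G$ whose composition with $G\to\Gamma$ is $\pi$.
\end{lemma}
\begin{proof} We need to show that the image $\xi\in H^2(\Gamma,M)$ of the class of the extension $H$ is zero. This is clear if $H^2(\Gamma,\Z\Gamma)=0$. A polycyclic-by-finite group is virtually a Poincar\'e duality group. For such a group $H^2(\Gamma,\Z\Gamma)$ vanishes unless $\Gamma$ is virtually $\Z^2$, in which case it is infinite cyclic \cite[Chapter VIII]{brown}.

In the latter case choose $k$ with $\Lambda_k\cong\Z^2$, and lift a basis of $\Lambda_k$ to $h_1,h_2\in L_k$. Under the isomorphism $H^2(\Lambda_k,M)\cong M_k$ the restriction of $\xi$ corresponds to $\pr_k\mu([h_1,h_2])=j_k([h_1,h_2])$. This is zero, since characters of $L_k$ vanish on commutators. By transfer $\xi$ has finite order, and so $\xi=0$.
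\end{proof}

\begin{lemma}\label{hol} If an embedding $\iota$ as in Lemma \ref{split} exists, then $\gamma a_i-\gamma^{-1}a_i\in\mu(B)$ for all $\gamma\in\Gamma$ and all $i$.
\end{lemma}
\begin{proof} Let $\alpha\colon A\to A$ be the homomorphism given by $\alpha(v_h)=u_{\iota(h)}$. For $x\in X_k$ we have
$$\rho_{k,x}\alpha\cong\Ind_{L_k}^H(x\iota)\cong\Ind_{N_k}^GF(x),\qquad\text{where }F(x)=f_k^{-1}(x\iota).$$
The map $F\colon X_k\to T(N_k)$ is continuous. Since $j_k=\pr_k\mu$ is onto, $F^*$ is the identity on $M_k$.

Choose a $2\times2$ projection over $C(\T^2)$ whose first Chern class generates $H^2(\T^2,\Z)$. Substituting the commuting unitaries $u_{a_i}$ and $u_{\gamma a_i}$, we obtain a $2\times2$ projection $P$ over $A$. Its ranges in the representations $\Ind_{N_k}^G\chi$ form a vector bundle over $T(N_k)$. With a suitable choice of orientation, the first Chern class of this bundle is
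$$\kappa=\sum_{q\in Q_k}qa_i\wedge q\gamma a_i\in\textstyle\bigwedge^2M_k.$$

We claim that the bundle of ranges of $\rho_{k,x}(\alpha P)$ over $X_k$ also has first Chern class $\kappa$. Let $X_k^\circ$ be the set of points with trivial stabilizer in $Q_k$. Its complement has codimension at least $4$, so $H^2(X_k^\circ,\Z)=H^2(X_k,\Z)$, and this group is torsion-free. Over $X_k^\circ$ the representations $\rho_{k,x}\alpha$ are irreducible, and their intertwiners with $\Ind_{N_k}^GF(x)$ form a line bundle. Both families act on trivial bundles, so the Chern class of this line bundle is killed by $|Q_k|$. Hence the line bundle is trivial, and our class is $F^*\kappa=\kappa$.

Choose a self-adjoint $2\times2$ matrix $y$ over $\C[\iota(H)]$ with $\|y-\alpha P\|<1/10$. Its spectral projection for $(1/2,\infty)$ is homotopic to $\alpha P$. Given $x\in X_k$ and $0\leq t\leq2\pi$, let $y(t)$ and $P(t)$ be the images of $y$ and of this spectral projection in the representation attached to the character $x\cdot x(1,i,e^{\sqrt{-1}\,t})$. Parallel transport around this circle is the solution of
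$$\dot U=[\dot P,P]\,U,\qquad U(0)=1,$$
where the bracket is the ring commutator. The determinant of the holonomy is
$$W_k(x)=\det\bigl(1+(U(2\pi)-1)P(0)\bigr)\in\T.$$
Up to sign, the homotopy class of $W_k\colon X_k\to\T$ is the contraction of $\kappa$ with the homology class of the circle. That homology class is the coefficient functional of $a_i$. So the class of $W_k$ is $\pm\pr_k(\gamma a_i-\gamma^{-1}a_i)$.

We next find a finite set $E\subseteq\mu(B)$ such that, for all large $k$,
\begin{equation}\label{near}
x|_E=x'|_E\quad\text{implies}\quad|W_k(x)-W_k(x')|<1.
\end{equation}
All bounds below are uniform in $k$, $x$ and $t$. The matrix $\dot y(t)$ has bounded norm, and its nonzero entries lie in the rows and columns indexed by a fixed finite subset of $\Gamma$. So its trace norm is bounded. By Runge's theorem and the Cauchy integral formula, there are polynomials in $y(t)$ which approximate $P(t)$ in operator norm, and whose derivatives in $t$ approximate $\dot P(t)$ in trace norm. Substitute them into the series of iterated integrals for $U$, and truncate the series. We find that $(U(2\pi)-1)P(0)$ is approximated in trace norm, as closely as we wish, by a fixed finite linear combination of iterated integrals. Each integrand is a product of values of $y$ and $\dot y$ with at least one factor $\dot y$. Such a product involves only the entries of $y(t)$ indexed by a fixed ball in $\Gamma$. Recall that
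$$|\det(1+Y)-\det(1+Y')|\leq\|Y-Y'\|_1\exp(1+\|Y\|_1+\|Y'\|_1).$$
Thus, up to an error less than $1/2$, the number $W_k(x)$ is determined by those entries.

Let $k$ be so large that the ball embeds in $Q_k$. For $\eta$ in the ball choose $h_\eta\in\pi^{-1}(\eta)$, and replace $\delta_\eta$ by its multiple $\rho_{k,x}(u_{\iota(h_\eta)})\delta_1$. This diagonal change of basis does not depend on $t$ and does not affect $W_k(x)$. The new entries of $\rho_{k,x}(u_{\iota(h)})$ on the ball are $0$ and the numbers
$$x\bigl(\mu(h_{\pi(h)\eta}^{-1}\,h\,h_\eta)\bigr).$$
Passing from $x$ to $x\cdot x(1,i,e^{\sqrt{-1}\,t})$ multiplies this operator by a diagonal matrix independent of $x$. Hence the relevant entries of $y(t)$ depend only on the values of $x$ on a fixed finite subset $E$ of $\mu(B)$. This proves \eqref{near}.

Average $W_k$ over the annihilator $E^\perp\leq X_k$. By \eqref{near} the result is a nowhere vanishing function on $X_k/E^\perp$, whose pullback is homotopic to $W_k$ in $\C\setminus\{0\}$. Therefore
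$$\pr_k(\gamma a_i-\gamma^{-1}a_i)\in\pr_k\langle E\rangle$$
for all large $k$. But for large $k$ the map $\pr_k$ is injective on any given finitely generated subgroup of $M$. So $\gamma a_i-\gamma^{-1}a_i\in\langle E\rangle\leq\mu(B)$.
\end{proof}

The main theorem now follows quickly.

\begin{theorem}\label{main} Let $\Gamma$ be an infinite group and $d\geq1$. Assume that one of the following holds.
\begin{itemize}
\item[(a)] The group $\Gamma$ is polycyclic-by-finite.
\item[(b)] The group $\Gamma$ is residually finite and amenable, it can be generated by $d$ elements, and $H^2(\Gamma,\Z\Gamma)=0$.
\end{itemize}
Then every discrete group whose reduced or full $C^*$-algebra is isomorphic to $C^*(\Z^d\wr\Gamma)$ is isomorphic to $\Z^d\wr\Gamma$. In particular, the amenable ICC group $\Z\wr\Z$ is $C^*$-superrigid.
\end{theorem}
\begin{proof} In both cases \eqref{rank} holds, and Lemmas \ref{split} and \ref{hol} apply. By Lemma \ref{hol}, the square of every element of $\Gamma$ fixes the image of each $a_i$ in $M/\mu(B)$. The squares generate a normal subgroup of finite index in $\Gamma$, and by normality this subgroup acts trivially on the whole module $M/\mu(B)$. It contains some $\Lambda_k$. Hence
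$$M/\mu(B)=M_k/\pr_k\mu(B)=0$$
by Theorem \ref{base}. So $\iota\colon H\to G$ is an isomorphism.
\end{proof}

Remark. The cohomological hypothesis in (b) was used only in Lemma \ref{split}. Without it, Theorem \ref{base} still shows that $H$ is an extension of a submodule of $(\Z\Gamma)^d$ by $\Gamma$.
\medskip

\begin{theorem}\label{retract} Every finitely generated residually finite amenable group is a retract of a finitely generated, residually finite, amenable, ICC group which is $C^*$-superrigid. There are continuum many pairwise non-isomorphic groups of this kind that are not elementary amenable.
\end{theorem}
\begin{proof} Let $\Gamma_0$ be the given group, and put $\Gamma=\Gamma_0\times\Z^3$. As a module over $\Z^3$ the group ring $\Z\Gamma$ is free, so $H^i(\Z^3,\Z\Gamma)=0$ for $i\leq2$. The Lyndon--Hochschild--Serre spectral sequence gives $H^2(\Gamma,\Z\Gamma)=0$. By Theorem \ref{main}(b), the group $\Z^d\wr\Gamma$ is $C^*$-superrigid for large $d$, and it retracts onto $\Gamma_0$.

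For the second claim, let $\Gamma_0$ range over Grigorchuk's continuum of pairwise non-isomorphic residually finite groups of intermediate growth \cite{gri}. These are amenable but not elementary amenable, and a countable group has only countably many finitely generated subgroups.
\end{proof}

\end{document}
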